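\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem*{prop*}{Proposition}
\newtheorem*{cor*}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\NN{\mathbb{N}}
\def\PP{\mathbb{P}}
\def\th{\vartheta}
\def\tth{\tilde{\vartheta}}
\def\sN{\mathsf{N}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Calabi--Yau degenerations and nilpotent orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that several-variable degenerations of Calabi--Yau manifolds obey
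constraints which are not consequences of Hodge theory. In a weakly semistable
degeneration, the limiting Yukawa couplings are proportional to the multidegrees
of an irreducible projective variety, and the degeneracy types along the faces
of the monodromy cone form a polymatroid representable over $\CC$. The second
constraint is sharp up to scaling, whereas nilpotent orbits realize every
polymatroid. Nilpotent orbits excluded in this way are exhibited for the Hodge
numbers $(1,3,3,1)$ and $(1,7,7,1)$.
\end{abstract}
\maketitle

\section{Introduction}

A polarized variation of Hodge structure on a product of $r$ punctured discs is
approximated near the origin by a nilpotent orbit $\exp(\sum z_iN_i)F^\bullet$
\cite{Sc}, subject to the polarization conditions of \cite{CKS1}. Much is known
about what these conditions allow. For $r=1$, Kerr and Pearlstein \cite{KP}
showed that a real orbit in the boundary of a Mumford--Tate domain (a \emph{naive
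boundary stratum}) contains the limit of a period map precisely when it is
rational and polarizable. Robles \cite{Ro} classified the polarizable strata. For
$r>1$, each face of the monodromy cone has a stratum of its own. Kerr, Pearlstein
and Robles \cite{KPR} (see also \cite{BPR}) studied how these strata fit together,
with the aim of restricting the degenerations of algebraic varieties. Their
results in the Calabi--Yau case have since been taken up in string theory, where
it has been asked whether the permitted patterns all occur in geometry \cite{GLP}.

This line of work sees a family only through its variation of Hodge structure.
The purpose of the present paper is to show that, for Calabi--Yau manifolds,
information is lost in this way. There are rational nilpotent orbits of
Calabi--Yau type, and even configurations of polarizable strata, that no weakly
semistable degeneration of Calabi--Yau manifolds attains. We also identify the
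missing condition, up to scaling, for the simplest invariant of such a
configuration: the dimensions of the essential skeleta along the faces.

Mirror symmetry suggests where to look. It predicts that a monodromy cone should
lie in the nef cone of another variety, with the Yukawa coupling as intersection
form \cite{Mo}. Intersection numbers of semiample divisors are known to be more
constrained than the Hodge--Riemann relations alone would indicate. This is the
gap between volume polynomials and Lorentzian polynomials \cite{BH,Hu1,Hu2}. It
is already visible in the supports, since the nonzero multidegrees of an
irreducible variety form an algebraic polymatroid \cite{CCLMZ}. We prove that the
monodromy of a Calabi--Yau degeneration falls on the geometric side of the gap.
For abelian varieties this is classical, and it underlies the use of matroids in
the Mumford construction (see \cite{EGFS}).

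\subsection*{Summary:}

Consider a nilpotent orbit of weight $n$ whose top Hodge piece $F^n$ is a line,
spanned by $\Omega_\infty$. For $I\subseteq[r]:=\{1,\dots,r\}$ and $y\in\RR^r$, set
\[
\rho(I):=\max\Big\{k\;\Big|\;\Big(\sum_{i\in I}N_i\Big)^k\Omega_\infty\ne0\Big\},
\qquad
P(y):=\epsilon\,Q\Big(\Big(\sum_i y_iN_i\Big)^d\Omega_\infty,\overline{\Omega}_\infty\Big).
\]
Here $d:=\rho([r])$, and the fourth root of unity $\epsilon$ makes $P$ positive on
$\RR^r_{>0}$. The number $\rho(I)$ depends only on the naive boundary stratum of
the face $I$. For $n=3$ its values $0,1,2,3$ are the types I, II, III, IV of
\cite{KPR}. When $d=n$, the coefficients of $P$ are the limiting Yukawa couplings.

By a \emph{Calabi--Yau degeneration} we mean a projective, weakly semistable
family over an $r$-dimensional base, whose smooth fibers have trivial canonical
bundle (Definition \ref{def deg}). Semistable families are included. We assume
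neither that the model is minimal nor that the degeneration is maximal. Our main
result (Theorem \ref{thm main}) is the following.

\begin{thm*}
For every Calabi--Yau degeneration there are an irreducible subvariety
$Y\subseteq\PP^{m_1}\times\cdots\times\PP^{m_r}$ of dimension $d$ and a constant $c>0$
such that
\[
P(y)=c\,(y_1h_1+\cdots+y_rh_r)^d\cdot[Y],
\]
where the $h_i$ are the hyperplane classes of the factors.
\end{thm*}

A \emph{polymatroid} is a monotone submodular function $\rho:2^{[r]}\to\NN$ with
$\rho(\emptyset)=0$. It is \emph{representable} over a field if there are subspaces
$U_1,\dots,U_r$ of a vector space with $\rho(I)=\dim\sum_{i\in I}U_i$. In \S5.2 we
deduce the

\begin{cor*}
The function $\rho$ of a Calabi--Yau degeneration is representable over $\CC$.
Conversely, every polymatroid representable over $\QQ$ comes from a Calabi--Yau
degeneration. Hence a homogeneous linear inequality among the $\rho(I)$ holds for
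all Calabi--Yau degenerations if and only if it holds for all complex subspace
arrangements.
\end{cor*}

Hodge theory imposes no such condition. The Hodge theory of matroids \cite{BHMPW}
gives (\S5.3) the

\begin{prop*}
Every polymatroid is the function $\rho$ of a rational nilpotent orbit of
Calabi--Yau type.
\end{prop*}

Examples are worked out in \S6. For instance, the period domain with Hodge
numbers $(1,7,7,1)$ has a nilpotent cone whose faces have types prescribed by the
Fano plane. No Calabi--Yau degeneration has this pattern of types.

The variety $Y$ is obtained from the theta ring of Gross and Siebert \cite{GS1},
whose associativity is the deepest result we use. In \S3 we turn the total space
of the family into a log Calabi--Yau pair in their sense, so that the theta ring
acquires a grading by $\NN^r$. In \S4 we prove that this ring is a domain, and that
it is finite over a subring generated in the degrees $e_1,\dots,e_r$. Both facts
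follow from the leading term of one product across each wall. That product is a
weak form of the wall relations of \cite{GHK,GS2}. Those papers treat maximal
boundaries and bases of dimension at most one, so we compute it directly.

Two limits of the theorem should be stated. First, weak semistability is assumed
over the given base. Every family acquires such a model after an alteration of
the base \cite{AK}, but the alteration may subdivide the monodromy cone. We do not
know whether the theorem holds for every smooth Calabi--Yau family over a
punctured polydisc. Second, we make no claim about summands of the cohomology of
varieties which are not Calabi--Yau.

\section{Preliminaries}

\subsection{Nilpotent orbits of Calabi--Yau type}

Let $(V,Q,F^\bullet,N_1,\dots,N_r)$ be a rational nilpotent orbit of weight $n$. It
is of \emph{Calabi--Yau type} if $F^{n+1}=0$ and $F^n=\CC\Omega_\infty$. Write
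\[
N(y):=\sum_i y_iN_i,\qquad N_I:=\sum_{i\in I}N_i,\qquad N:=N_{[r]}.
\]
All $N(y)$ with $y\in\RR^r_{>0}$ polarize the same mixed Hodge structure
\cite{CKS1}, in which $\Omega_\infty$ is primitive of type $(n,d)$. So
$N(y)^{d+1}\Omega_\infty=0$ identically in $y$, and $P>0$ on $\RR^r_{>0}$.

The limiting mixed Hodge structure of the face $I$ has Hodge filtration
$\exp(\sum_{j\notin I}z_jN_j)F^\bullet$, and its top piece has type $(n,\rho(I))$.
This type is determined by the naive boundary stratum of the face
\cite[\S1.2]{KPR}. It can also be read off from $P$.

\begin{lem}\label{lem descent}
$\rho(I)$ is the largest $k\le d$ with
$Q(N_I^kN^{d-k}\Omega_\infty,\overline\Omega_\infty)\ne0$. It is also the degree of $P$
in the variables $\{y_i\}_{i\in I}$.
\end{lem}

\begin{proof}
Put $k=\rho(I)$. Since $N_I$ is a positive combination of the $N_i$ with $i\in I$,
and these polarize a common mixed Hodge structure, all monomials of degree $k+1$ in
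them kill $\Omega_\infty$. It remains to prove the nonvanishing.

We apply the descent lemma $k$ times (\cite[1.16]{CKS2}, \cite{Ca}). It says that
$N_I^kV$, with the form $(N_I^ka,N_I^kb)\mapsto Q(a,N_I^kb)$, is a mixed Hodge
structure with weights centered at $n-k$ and polarized by $N$. The vector
$N_I^k\Omega_\infty$ is nonzero, has type $(n-k,d-k)$, and is killed by $N^{d-k+1}$. It
is therefore primitive, and the Hodge--Riemann relations give the claim.
\end{proof}

\subsection{Degenerations and their skeleta}

Let $S$ be a smooth affine complex variety of dimension $r$ and $s_0\in S$. Let
$t=(t_1,\dots,t_r):S\to\mathbb A^r$ be \'etale with $t^{-1}(0)=\{s_0\}$, and put
$S^\circ:=\{t_1\cdots t_r\ne0\}$. We shrink $S$ around $s_0$ whenever convenient.

\begin{defn}\label{def deg}
A \emph{Calabi--Yau degeneration} is a projective morphism $f:X\to S$ with
connected fibers, where $X$ is normal, such that:

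(a) over $S^\circ$ the fibers are smooth $n$-folds with trivial canonical bundle;

(b) $f$ is weakly semistable \cite{AK}. That is, with
$D:=X\setminus f^{-1}(S^\circ)$, the pair $(X,D)$ is toroidal without
self-intersection, and $f$ is toroidal and equidimensional with reduced fibers.
\end{defn}

The monodromy on $H^n$ is then unipotent, and its primitive part gives a
nilpotent orbit of Calabi--Yau type at $s_0$. The variety $X$ is Gorenstein with
rational singularities \cite[\S6]{AK}. Triangulating the cones without adding rays
preserves (a) and (b), so we assume that $X$ is $\QQ$-factorial.

The sheaf $f_*\omega_{X/S}$ is the canonical extension of the line bundle $F^n$
\cite{Ka}. Let $\Omega$ be a generator, and put
\[
\omega:=\Omega\wedge\frac{dt_1}{t_1}\wedge\cdots\wedge\frac{dt_r}{t_r},
\qquad E:=\dv(\Omega)=\dv(\omega)+D.
\]
The divisor $E$ is effective, Cartier, and supported on $D$. Because $\Omega$ is a
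generator, every prime divisor of $S$ is dominated by a prime divisor of $X$ that
is not contained in $E$. In the terminology of \cite{Bi}, $E$ is \emph{very
exceptional} over $S$.

Let $U:=X\setminus\operatorname{Supp}E$, and let $B$ be the cone complex of this
toroidal variety. We may assume that $s_0$ lies in the closure of the image of
every stratum of $U$. The orders of vanishing of the $t_i$ define a map
\[
\deg:B\to\RR^r_{\ge0}.
\]
By weak semistability,
\begin{equation}\label{eq rays}
\text{the generator of each ray of $B$ has degree $e_i$ for some $i$,}
\end{equation}
where $e_1,\dots,e_r$ is the standard basis. For $y\in\ZZ^r_{>0}$, the fiber
$B_y:=\deg^{-1}(y)$ is the essential skeleton of the restriction of $f$ to the disc
$t_i=s^{y_i}$. We write $B(\ZZ)$ and $B_y(\ZZ)$ for the sets of integral points.

\section{From degenerations to log Calabi--Yau pairs}

\subsection{A good model}

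We shall twice use the following theorem of Birkar \cite[Thm. 1.8]{Bi}. Suppose
that the log canonical divisor of a $\QQ$-factorial dlt pair is equivalent, over a
base, to an effective very exceptional divisor. Then the minimal model program
with scaling over that base terminates, and it contracts that divisor. Every curve
contracted along the way lies in the transform of the divisor, so the program is
an isomorphism on its complement.

Apply this first to $(X,0)$ over $S$, where $K_X\sim_SE$. We obtain a
$\QQ$-factorial variety $X^m\supseteq U$, projective over $S$. On it
$\dv(\omega)=-D^m$, where $D^m$ is the reduced preimage of $S\setminus S^\circ$. For any
divisor $\Gamma$ over $X$, the log discrepancies are related by
\[
a(\Gamma,X^m,D^m)=a(\Gamma,X,D)+\ord_\Gamma E .
\]
So $(X^m,D^m)$ is log canonical, and all its lc centers meet $U$.

Next choose a projective toroidal resolution $U'\to U$. We choose it so that each
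cone of the corresponding subdivision $B'$ of $B$ is determined by its rays.
Extend it to a log resolution of $(X^m,D^m)$ which is an isomorphism over
$S^\circ$. On that resolution, $\dv(\omega)$ plus the reduced boundary is effective,
exceptional over $X^m$, and disjoint from $U'$. Birkar's theorem over $X^m$ now
gives a $\QQ$-factorial dlt pair $(X^d,D^d)$, with $X^d\supseteq U'$ and
$\dv(\omega)=-D^d$. Its lc centers are the closures of the strata of $U'$.

Finally, let $X'\to X^d$ be a projective log resolution which is an isomorphism
over the snc locus, and let
\[
\pi:X'\to X^m
\]
be the composite. Then $\pi^{-1}(U)=U'$. The reduced boundary $D'$ has simple normal
crossings, and $\dv(\omega)+D'$ is effective. We call a component of $D'$ \emph{bad}
if it occurs in this divisor, and \emph{good} otherwise. The bad components are
those exceptional over $X^d$. The nonempty intersections of good components, which
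we call \emph{good strata}, are the closures $Z_\sigma$ of the strata of $U'$. They
are indexed by the cones $\sigma$ of $B'$.

\subsection{Links}

\begin{defn}
Let $\tau$ be a cone of $B'$, and put $W:=Z_\tau$. We call $\tau$ a \emph{link} if:

(a) exactly two cones $\sigma_+,\sigma_-$ properly contain $\tau$, and both are
maximal;

(b) some dense open subset $W^\circ\subseteq W$ is a $\PP^1$-bundle over a variety $T$,
on which $Z_\pm:=Z_{\sigma_\pm}$ cut out sections;

(c) $W^\circ$ meets no component of $D'$ other than those containing $Z_+$ or $Z_-$.
\end{defn}

We write $\ell$ for a fiber of $W^\circ\to T$. If $\sigma$ is maximal, then
$\Res\omega$ is a nonzero holomorphic top form on $Z_\sigma$, so $Z_\sigma$ is not
uniruled. Hence $T$ is not uniruled, and
\begin{equation}\label{eq only}
\parbox{0.8\textwidth}{the only rational curve in $W$ through a very general point
of $W$, $Z_+$ or $Z_-$ is the fiber $\ell$ through that point.}
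\end{equation}

\begin{prop}\label{prop links}
(i) The maximal cones of $B'$ have the same dimension, and their strata lie over
$s_0$. Any two are joined by a chain in which consecutive cones share a link. The
integral $\int_{Z_\sigma}|\Res\omega|^2$ is the same for all of them.

(ii) A codimension-one cone of $B'$ which meets the interior of a maximal cone of
$B$ is a link, and its curves $\ell$ are contracted by $\pi$.
\end{prop}

\begin{proof}
In case \emph{(ii)}, $W\cap U'$ is a toric $\PP^1$-bundle over a minimal stratum of
$U$, and the assertions are clear.

For \emph{(i)}, note that the fiber of $X^d$ over $s_0$ is an intersection of unions
of components of $D^d$. So it is a union of lc centers. By Koll\'ar's theorem
\cite[Thm. 4.40]{Ko}, any two minimal lc centers of $(X^d,D^d)$ are joined by a
chain with the following property. Consecutive members $Z_\pm$ lie in an lc center
$W^d$ with the same image in $S$. Moreover $W^d$, with its different, is crepant
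birational to a $\PP^1$-fibration whose only lc centers are two sections, and these
correspond to $Z_\pm$. Thus the minimal lc centers have equal dimension and lie over
$s_0$. By the residue theorem on the general fiber, the residues of $\omega$ on $Z_+$
and $Z_-$ agree up to sign.

Let $W\subseteq X'$ be the strict transform of $W^d$. Since $Z_+$ is not uniruled, the
$\PP^1$-fibration is the maximal rationally connected fibration of $W$. It is
therefore proper over a dense open subset of its base. This gives (a), (b) and
\eqref{eq only}. It remains to show that the general fiber $\ell$ misses the bad
components.

We first claim that $(X^d,D^d)$ is snc at the general point $x$ of any prime
divisor $\Gamma\subset W^d$. This is the argument of \cite[\S4]{NXY}. If $\Gamma$ is an lc
center, the claim is part of the dlt condition. Otherwise, the only components of
$D^d$ through $x$ are the $k$ components containing $W^d$. Near $x$, take an abelian
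cover $\tilde X$, \'etale in codimension one, on which these become Cartier. The
pulled-back pair is dlt. So the $k$ Cartier divisors cut out a normal variety
$\tilde W$, which is smooth at a point $\tilde x$ over $x$. Hence $\tilde X$ is smooth at
$\tilde x$, with snc boundary.

Since $x$ is general in $\Gamma$, the stabilizer of $\tilde x$ fixes the preimage of
$\Gamma$ pointwise near $\tilde x$. It also preserves $\Res\omega$, a top form on
$\tilde W$ which does not vanish at $\tilde x$. So it fixes $\tilde W$ pointwise near
$\tilde x$. But the cover is \'etale over the generic point of $W^d$, where $X^d$ is
smooth. The stabilizer is therefore trivial, and the claim follows.

Consequently a bad component meets $W$ in divisors which are contracted by
$W\to W^d$. As $W^d$ underlies a dlt pair, the fibers of this map are rationally
chain connected \cite[\S1]{HM}. So every point of such a divisor lies on a
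contracted rational curve. If the divisor dominated $T$, then at a very general
point this curve would be a fiber $\ell$, because $T$ is not uniruled. But a general
$\ell$ is not contracted. This proves (c).
\end{proof}

\subsection{The volume of the skeleton}

\begin{prop}\label{prop vol}
The complex $B$ has pure dimension $d+r$. There is a constant $c_0>0$ such that for
all $y\in\ZZ^r_{>0}$,
\[
P(y)=c_0\vol(B_y),\qquad\text{where }\ \vol(B_y):=\lim_{k\to\infty}k^{-d}\,\#B_{ky}(\ZZ).
\]
\end{prop}

\begin{proof}
By Proposition \ref{prop links}, $B$ has pure dimension $d'+r$ for some $d'$, and
the strata of its maximal cones lie over $s_0$. By \eqref{eq rays}, $\deg$ maps the
lattice of each maximal cone onto $\ZZ^r$.

Restrict $f$ to the disc $t_i=s^{y_i}$, and put $\lambda:=\log|s|^{-1}$. The result is
again weakly semistable \cite[\S6]{AK}. We apply \cite[Thm. 3.4]{BJ} to a toroidal
resolution of it, and obtain
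\[
\int_{X_s}|\Omega|^2\ \sim\ C\,\lambda^{d'}\sum_\sigma
\vol(\sigma\cap B_y)\int_{Z_\sigma}|\Res\omega|^2\qquad(s\to0).
\]
Here $\sigma$ runs over the maximal cones of $B'$, the volumes are $d'$-dimensional
and normalized by the lattice, and $C>0$ does not depend on $y$. The last factor is
independent of $\sigma$ by Proposition \ref{prop links}(i).

On the other hand, $\Omega$ generates the canonical extension of $F^n$. So by the
nilpotent orbit theorem \cite{Sc}, the left side equals
\[
\big|Q\big(e^{\sqrt{-1}\,\lambda N(y)/\pi}\,\Omega_\infty,\overline\Omega_\infty\big)\big|+o(1)
\]
(here $\pi$ is the number). This is asymptotic to a constant multiple of
$\lambda^dP(y)$. Comparing the two expressions gives $d'=d$ and the formula.
\end{proof}

\subsection{Compactification}

Gross and Siebert call a projective snc pair \emph{log Calabi--Yau} if its log
canonical divisor is numerically equivalent to an effective $\QQ$-divisor supported
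on the boundary. Fix such an expression. The components with coefficient zero are
called good, and the cones spanned by them form the \emph{skeleton}. This notion is
flexible enough to include the total space of our family.

\begin{lem}\label{lem compact}
There is a log Calabi--Yau pair $(\bar X,\bar D)$ with $\bar X\supseteq X'$, such that:

(i) $\bar D$ contains $D'$ and $\bar X\setminus X'$, and agrees with $D'$ near the fiber
over $s_0$;

(ii) the good components of $\bar D$ are the closures of those of $D'$, and the
skeleton is $B'$;

(iii) $f$ extends to a morphism $\bar f:\bar X\to\bar S$, and the pullback of some ample
divisor on $\bar S$ is supported on bad components.
\end{lem}

\begin{proof}
Let $\bar S$ be the closure of $S$ in a projective space, and $L$ the hyperplane at
infinity. Choose a smooth projective $\bar X\supseteq X'$ mapping to $\bar S$, such that
the union $\bar D_0$ of $D'$ and $\bar X\setminus X'$ is an snc divisor. The support of
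$\bar f^*L$ is $\bar X\setminus X'$. So for $m\gg0$ the divisor
\[
\Lambda:=\dv(\omega)+\bar D_0+m\bar f^*L
\]
is effective, and its support contains every component at infinity. Let
$L'\in|(m+1)L|$ be general, and put $\bar D:=\bar D_0+\bar f^*L'$. This is snc, and
\[
K_{\bar X}+\bar D\equiv\Lambda+\tfrac1{m+1}\bar f^*L'.
\]
All the new components are bad. By transversality, no intersection of good
components has an irreducible component at infinity. So the skeleton is $B'$.
\end{proof}

\section{The theta ring}

\subsection{The construction of Gross and Siebert}

Write $\bar D=\sum_v\bar D_v$. A point $p\in B'(\ZZ)=B(\ZZ)$ is determined by its
coordinates $p_v\in\NN$, which vanish for bad $v$. Let $Z_p$ be the closed stratum of
the smallest cone of $B'$ containing $p$.

Given $p,p',u\in B(\ZZ)$ and $\beta\in H_2(\bar X,\ZZ)$, choose a point $z$ in the open
stratum of $Z_u$. Gross and Siebert define a proper Deligne--Mumford stack
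$\mathcal M(\beta,z)$ of genus zero punctured log maps
\[
g:(C,x,x',x_{\rm out})\to\bar X
\]
of class $\beta$. The contact orders are $p$, $p'$ and $-u$, and a point constraint is
imposed which forces $g(x_{\rm out})=z$. We use the following results.

\begin{thm}[{\cite[\S\S1.1--1.3, \S3]{GS1}}]\label{thm GS}
There are rational numbers $\sN^\beta_{pp'u}$, independent of $z$, with these
properties.

(a) The rule $\th_p\th_{p'}=\sum_{u,\beta}\sN^\beta_{pp'u}\,t^\beta\,\th_u$, with formal
variables $t^\beta$, is commutative and associative in each total class, with unit
$\th_0$.

(b) $\sN^0_{pp'u}=1$ if $p$ and $p'$ lie in a common cone of $B'$ and have sum $u$.
Otherwise $\sN^0_{pp'u}=0$.

(c) If $\mathcal M(\beta,z)$ is empty, then $\sN^\beta_{pp'u}=0$. If it is not, then
\begin{equation}\label{eq bal}
p_v+p'_v-u_v=\bar D_v\cdot\beta\qquad\text{for all }v,
\end{equation}
and $\sN^\beta_{pp'u}=\deg[\mathcal M(\beta,z)]^{\rm vir}$.

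(d) This virtual class is the virtual pullback of the fundamental class of a stack
of pure dimension zero, consisting of point-constrained maps to the Artin fan. The
relative tangent and obstruction spaces are $H^0$ and $H^1$ of
$g^*\Theta(-x_{\rm out})$, where $\Theta$ is the log tangent bundle of
$(\bar X,\bar D)$.
\end{thm}

We also need the form of \eqref{eq bal} on a single component \cite[\S2]{ACGS}. Each
marked point of $C$, and each branch of a node, has an integer contact order along
$\bar D_v$. The two branches of a node have opposite orders. On a component $C_a$ of
$C$, the orders add up to $\bar D_v\cdot g_*[C_a]$. If $g(C_a)\not\subseteq\bar D_v$, they
are all nonnegative.

By \eqref{eq bal}, a contributing class has degree zero on every bad component. By
Lemma \ref{lem compact}(iii), the curve then lies in a fiber of $\bar f$, namely the
one through $z$. This is a fiber over a point of $S$. Each $\dv(t_i)$ is supported on
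$\bar D$, so \eqref{eq bal} also gives $\deg u=\deg p+\deg p'$.

Since $X^m$ is $\QQ$-factorial, we can choose a Cartier divisor $H_0$ on $X^m$, ample
over $S$, and a $\pi$-exceptional divisor $G$, such that
\[
H:=\pi^*H_0-G
\]
is ample over $S$. The divisor $G$ is supported on $D'$. Only finitely many classes
of curves in fibers over $S$ have a given $H$-degree. We may therefore substitute
$t^\beta=q^{H\cdot\beta}$ and obtain an $\NN^r$-graded $\CC[[q]]$-algebra
\[
R:=\bigoplus_{p\in B(\ZZ)}\CC[[q]]\,\th_p ,\qquad \operatorname{rank}R_y=\#B_y(\ZZ).
\]
By (b), $R/qR$ is the Stanley--Reisner ring of $B'$. Its spectrum is the reduced
union of affine spaces $V_\sigma$, one for each maximal cone. By Nakayama's lemma,
applied in each degree, $R$ is finitely generated.

\subsection{A product across a link}

\begin{prop}\label{prop wall}
Let $\tau$ be a link, and put $m:=H\cdot\ell$. There are integral points $p,p',u$ in
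the relative interiors of $\sigma_+,\sigma_-,\tau$, and a number $\nu>0$, such that
\[
\th_p\th_{p'}\equiv\nu\,q^m\,\th_u\pmod{q^{m+1}}.
\]
The only class of $H$-degree at most $m$ which contributes to this product is
$[\ell]$.
\end{prop}

\begin{proof}
Let $v_1,\dots,v_k$ generate $\tau$, and let $v_\pm$ be the remaining generator of
$\sigma_\pm$. Choose an integer $b$ with $|\bar D_{v_j}\cdot\gamma|\le b$ for all $j$, and
for all effective classes $\gamma$ in fibers over $S$ with $H\cdot\gamma\le m$. Put
\[
p:=v_++(2b+1)\sum_jv_j,\qquad p':=v_-+(2b+1)\sum_jv_j .
\]
Take any $u\in B(\ZZ)$, a very general $z\in Z_u$, and a map $g$ in
$\mathcal M(\beta,z)$ with $H\cdot\beta\le m$. By \eqref{eq bal} we have $u_{v_j}>2b$ for
all $j$. So $Z_u$ is one of $W$, $Z_+$, $Z_-$.

\emph{The curve is a fiber.} Let $C_0\subseteq C$ be the smallest connected union of
components containing the three marked points. Fix $j$. Each marked point has
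contact order along $\bar D_{v_j}$ greater than $2b$ in absolute value. A node joining
two components of $C_0$ separates one marked point from the other two. Summing the
contact orders over the side containing that one point, we see that the order at
the node exceeds $b$ in absolute value. So every component of $C_0$ has a special
point whose order exceeds $b$ in absolute value.

On a component not mapped into $\bar D_{v_j}$, the orders are nonnegative and have sum
at most $b$. Hence every component of $C_0$ maps into $\bar D_{v_j}$. As $j$ was
arbitrary, $g(C_0)\subseteq W$.

Now $g(x)\in Z_+$ and $g(x')\in Z_-$, and these strata are disjoint. So $g(C_0)$ is a
connected union of rational curves in $W$, and it contains $z$. By \eqref{eq only} it
contains the fiber $\ell_z$ through $z$. Since $H\cdot\beta\le m$, we conclude that
$g_*[C]=\ell_z$ as cycles. Equation \eqref{eq bal} now determines $u$. We have
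$\bar D_{v_\pm}\cdot\ell=1$, and $\ell$ meets no components besides these and the
$\bar D_{v_j}$. Therefore $u$ lies in the interior of $\tau$.

\emph{The invariant is positive.} Fix this $u$, and let $\beta=[\ell]$. There is an
exact sequence
\[
0\to\mathcal O_W^{\oplus k}\to\Theta|_W\to\Theta_W(-\log\partial W)\to0 .
\]
On $\ell_z$, the last term is an extension of the trivial normal bundle of $\ell_z$ by
$\Theta_{\ell_z}(-\log(Z_++Z_-))\cong\mathcal O$. So $\Theta|_{\ell_z}$ is trivial. It
follows that $g^*\Theta$ is trivial for every $g$ in $\mathcal M(\beta,z)$. As $C$ has
genus zero, both cohomology groups of $g^*\Theta(-x_{\rm out})$ vanish. By Theorem
\ref{thm GS}(d), $\mathcal M(\beta,z)$ is \'etale over a stack of pure dimension zero,
and its virtual class is its fundamental class.

It remains to see that $\mathcal M(\beta,z)$ is not empty. Take $C=\ell_z$, with
$x=C\cap Z_+$, $x'=C\cap Z_-$ and $x_{\rm out}=z$. By the choice of $u$, there are
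isomorphisms
\[
\mathcal O(\bar D_v)|_C\cong\mathcal O_C(p_vx+p'_vx'-u_vx_{\rm out})
\]
for all $v$, since the two sides have the same degree. For $v\notin\{v_1,\dots,v_k\}$
they can be chosen to match the tautological sections. For $v=v_j$, the section of
the left side vanishes on $C$. These data define a basic punctured map whose
tropical curve has a single vertex, moving freely in $\tau$. Its basic monoid $\NN^k$
is the characteristic monoid of $\bar X$ at $z$. So evaluation at $x_{\rm out}$ is
strict at this map, and the point constraint imposes only the condition
$g(x_{\rm out})=z$, which holds. Hence $\nu:=\sN^{[\ell]}_{pp'u}>0$.
\end{proof}

\subsection{Irreducibility}

Let $K$ be an algebraic closure of $\CC((q))$, and put $R_K:=R\otimes_{\CC[[q]]}K$.

\begin{prop}\label{prop domain}
$R_K$ is an integral domain.
\end{prop}

\begin{proof}
It suffices to show that $R':=R\otimes\CC[[\varpi]]$ is a domain whenever $\varpi$ is a
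root of $q$. The ring $R'$ is free over $\CC[[\varpi]]$, and $R'/\varpi R'$ is reduced.
So $R'$ is reduced.

Let $\mathfrak p$ be a minimal prime of $R'$. It is homogeneous and meets
$\CC[[\varpi]]$ in zero, so $V(\mathfrak p,\varpi)$ is nonempty. Because $\varpi$ is a
nonzerodivisor, the minimal primes over $\mathfrak p+(\varpi)$ are associated primes of
$R'/\varpi R'$. Hence $V(\mathfrak p,\varpi)$ is a union of some of the $V_\sigma$. The
local ring of $R'$ at the generic point of $V_\sigma$ has maximal ideal $(\varpi)$, so it
is a discrete valuation ring. Thus each $V_\sigma$ lies in exactly one
$V(\mathfrak p)$. By Proposition \ref{prop links}(i), it now suffices to prove that,
for a link $\tau$,
\[
V_{\sigma_+}\subseteq V(\mathfrak p)\ \Longrightarrow\ V_{\sigma_-}\subseteq V(\mathfrak p).
\]

Suppose this fails. Let $A$ be the local ring of the domain $R'/\mathfrak p$ at the
generic point of $V_\tau=V_{\sigma_+}\cap V_{\sigma_-}$. The only cones containing $\tau$
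properly are $\sigma_\pm$. So the only prime of $A$ which is minimal over $\varpi$ is
that of $V_{\sigma_+}$.

Take $p,p',u$ as in Proposition \ref{prop wall}. Then $\th_u$ is a unit of $A$, so
$\th_p\th_{p'}$ is $q^m$ times a unit. The element $\th_p$ is not a unit of $A$, since
$p\notin\tau$. By Krull's theorem it lies in a prime of height one. That prime
contains $q$, so it is the prime of $V_{\sigma_+}$. But $\th_p$ does not vanish on
$V_{\sigma_+}$, a contradiction.
\end{proof}

\subsection{Finiteness}

The subdivision $B'$ need not satisfy \eqref{eq rays}. We now use the model $X^m$ to
return from $B'$ to $B$.

\begin{prop}\label{prop finite}
$R_K$ is a finite module over the subalgebra generated by the $\th_w$, where $w$ runs
over the generators of the rays of $B$.
\end{prop}

\begin{proof}
Write $G=\sum g_vD'_v$, and put
\[
G(p):=\sum g_vp_v,\qquad \tth_p:=q^{G(p)}\th_p .
\]
By \eqref{eq bal}, every contributing class satisfies
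\begin{equation}\label{eq shift}
H\cdot\beta=\pi^*H_0\cdot\beta-G(p)-G(p')+G(u).
\end{equation}
Therefore
\[
\tth_p\tth_{p'}=\sum_{u,\beta}\sN^\beta_{pp'u}\,q^{\pi^*H_0\cdot\beta}\,\tth_u ,
\]
and the exponents are nonnegative. So $\tilde R:=\bigoplus_p\CC[[q]]\tth_p$ is a ring, and
$\tilde R\otimes K=R_K$. By Nakayama's lemma in each degree, it suffices to prove that
$R^0:=\tilde R/q\tilde R$ is finite over $\CC[\tth_w]_w$.

The product in $R^0$ counts only curves contracted by $\pi$. Let $\sigma$ be the
smallest cone of $B$ containing $u$, and take $z\in Z_u$ general. Then $\pi(z)$ lies in
the stratum of $U$ indexed by $\sigma$. The curve lies in the toric fiber
$\pi^{-1}(\pi(z))$, so $p,p'\in\sigma$. Each integral linear function on $\sigma$ defines a
divisor which is principal near that fiber. Hence \eqref{eq bal} gives $u=p+p'$ in
$\sigma$.

It follows that, for each maximal cone $\sigma$ of $B$, the $\tth_p$ with $p\notin\sigma$
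span an ideal of $R^0$. The quotient $R^0_\sigma$ has basis $\{\tth_p\}_{p\in\sigma}$, with
\[
\tth_p\tth_{p'}=n(p,p')\,\tth_{p+p'}
\]
for certain rational numbers $n(p,p')$. We know two things about these numbers.
\begin{enumerate}
\item If $p,p'$ lie in a common cone of $B'$, then $n(p,p')=1$. Indeed, $G$ is linear
on that cone, so \eqref{eq shift} forces $\beta=0$.
\item Let $\tau$ be a codimension-one cone of $B'$ meeting the interior of $\sigma$,
and take $p,p',u$ from Proposition \ref{prop wall}. Then $p+p'=u$ and
$n(p,p')=\nu\ne0$. Indeed, $\ell$ is contracted by $\pi$. By \eqref{eq shift}, every
contracted class which contributes has the same $H$-degree as $\ell$, and so equals
$[\ell]$.
\end{enumerate}

We claim that $n(p,p')$ is never zero. Choose $p_0$ interior to a maximal cone of $B'$
inside $\sigma$. By (1), $\tth_{p_0}$ is not nilpotent, so some prime $\mathfrak q$ of
$R^0_\sigma$ does not contain it. Let $M:=\{p\mid\tth_p\notin\mathfrak q\}$. By (1), if $M$
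contains an interior point of a cone of $B'$, then it contains all the integral
points of that cone. Suppose $M$ contains those of $\sigma_+$, and let $\tau$ be a face
of $\sigma_+$ as in (2). Then $u\in M$, so $p'\in M$, and hence $M$ contains the integral
points of $\sigma_-$. Since $\sigma$ is convex, $M$ is the set of all integral points of
$\sigma$. As $\mathfrak q$ is prime, the claim follows.

Every integral point of $\sigma$ is the sum of a point in a fixed finite set and a
nonnegative integral combination of the ray generators of $\sigma$. By the claim,
$R^0_\sigma$ is finite over $\CC[\tth_w]_w$. So is the submodule
$R^0\subseteq\bigoplus_\sigma R^0_\sigma$.
\end{proof}

\section{Main results}

\subsection{Yukawa couplings are multidegrees}

\begin{thm}\label{thm main}
For every Calabi--Yau degeneration there are an irreducible complex subvariety
$Y\subseteq\prod_{i=1}^r\PP^{m_i}$ of dimension $d$ and a constant $c>0$ such that
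\[
\epsilon\,Q\big(N_1^{a_1}\cdots N_r^{a_r}\Omega_\infty,\overline\Omega_\infty\big)
=c\;h_1^{a_1}\cdots h_r^{a_r}\cdot[Y]
\qquad\text{whenever }\textstyle\sum_i a_i=d .
\]
\end{thm}

\begin{proof}
Let $A\subseteq R_K$ be the subalgebra of Proposition \ref{prop finite}. It is a domain
by Proposition \ref{prop domain}. By \eqref{eq rays} it is generated in the degrees
$e_1,\dots,e_r$, and each of these degrees occurs. So $A$ is the multihomogeneous
coordinate ring of an irreducible subvariety $Y$ of a product of $r$ projective
spaces over $K$.

The ring $R_K$ is a finite graded $A$-module containing $A$. It defines a coherent
sheaf on $Y$ of some rank $e\ge1$. When all $y_i$ are large, the number
$\#B_y(\ZZ)=\dim(R_K)_y$ is given by the Hilbert polynomial of this sheaf. Comparing
leading terms, we get $\dim Y=d$ and
\[
\vol(B_y)=\frac e{d!}\Big(\sum_iy_ih_i\Big)^d\cdot[Y].
\]
Now apply Proposition \ref{prop vol} and compare coefficients. Since $K$ is abstractly
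isomorphic to $\CC$, we may regard $Y$ as a complex variety.
\end{proof}

\subsection{The degeneracy types}

\begin{thm}\label{thm poly}
(i) The function $\rho$ of a Calabi--Yau degeneration is representable over $\CC$.

(ii) Every polymatroid representable over $\QQ$ is the function $\rho$ of a
Calabi--Yau degeneration whose smooth fibers are abelian varieties.

(iii) A homogeneous linear inequality among the numbers $\rho(I)$ holds for all
Calabi--Yau degenerations in $r$ variables if and only if it holds for all
arrangements of $r$ complex subspaces.
\end{thm}

\begin{proof}
\emph{(i)} Let $\mathrm{pr}_I$ be the projection of $Y$ to $\prod_{i\in I}\PP^{m_i}$. Put
$h_I:=\sum_{i\in I}h_i$ and $h:=h_{[r]}$. By Lemma \ref{lem descent} and Theorem
\ref{thm main}, $\rho(I)$ is the largest $k$ with $h_I^kh^{d-k}\cdot[Y]\ne0$. Since $h$ is
ample, this is $\dim\mathrm{pr}_I(Y)$.

At a general point of $Y$, let $U_i$ be the image of the cotangent space of
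$\PP^{m_i}$ in the cotangent space of $Y$. By generic smoothness,
$\dim\sum_{i\in I}U_i=\dim\mathrm{pr}_I(Y)$.

\emph{(ii)} Let $U_1,\dots,U_r$ be subspaces spanning $\QQ^d$, and choose finite
spanning sets $\mathcal U_i\subset U_i\cap\ZZ^d$. Let $\phi:\RR\to\RR$ be the piecewise linear
function which interpolates $x(x-1)/2$ at the integers. For a large odd $k$, put
\[
b_i(m):=\frac1k\sum_{u\in\mathcal U_i}\phi(k\langle u,m\rangle)\quad(m\in\RR^d),
\qquad A_i:=k\sum_{u\in\mathcal U_i}uu^{T}.
\]
Each $b_i$ is convex with integral slopes. For $\lambda\in\ZZ^d$, the function
$b_i(m+\lambda)-b_i(m)$ is integral affine, with linear part $A_i\lambda$.

Mumford's construction (\cite{Mu}; see \cite{EGFS} for several variables) takes the
toric variety of the polyhedron $\{(m,\eta)\mid\eta_i\ge b_i(m)\text{ for all }i\}$ and
divides it by $\ZZ^d$. The result is a projective toroidal family over a polydisc,
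with abelian varieties as smooth fibers and with trivial relative canonical sheaf.
Every ray of the fan is generated by a vector of the form $(\mu,e_i)$ with
$\mu\in\ZZ^d$. So the family is equidimensional with reduced fibers. For large $k$, no
cone has two of its faces identified, so there are no self-intersections.

The projective embedding, the toric charts and the trivialization of the canonical
sheaf are finite data. By Artin approximation, we may replace the family by an
algebraic one with the same cone complex (cf. \cite{EGFS}).

The skeleton $B_y$ is the torus $\RR^d/(\sum y_iA_i)\ZZ^d$. By Proposition
\ref{prop vol}, $P(y)$ is proportional to $\det(\sum y_iA_i)$. By Lemma
\ref{lem descent},
\[
\rho(I)=\operatorname{rank}\sum_{i\in I}A_i=\dim\sum_{i\in I}U_i .
\]

\emph{(iii)} One direction follows from \emph{(i)}. For the other, the Nullstellensatz
lets us replace a complex arrangement by one over a number field with the same
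function $\rho$. Restriction of scalars to $\QQ$ multiplies $\rho$ by the degree of the
field. Now apply \emph{(ii)}.
\end{proof}

\subsection{What Hodge theory allows}

Let $V=\bigoplus_{k=0}^dV^k$ be a graded rational vector space. Suppose it carries a
nondegenerate symmetric pairing $\langle\ ,\ \rangle$ between $V^k$ and $V^{d-k}$, and
commuting self-adjoint operators $N_i$ of degree one. Assume that $\dim V^0=1$, and
that every $N(y)$ with $y\in\RR^r_{>0}$ satisfies the hard Lefschetz theorem and the
Hodge--Riemann relations. Put
\[
Q(a,b):=(-1)^k\langle a,b\rangle\quad(a\in V^k),\qquad F^p:=\bigoplus_{k\le d-p}V^k_\CC .
\]
These data define a Hodge--Tate structure polarized by every $N(y)$. By \cite{CKS1}
they therefore define a nilpotent orbit (see \cite{Ca}). It has weight $d$ and is of
Calabi--Yau type, with $\Omega_\infty$ spanning $V^0$.

\begin{prop}\label{prop all}
Every polymatroid is the function $\rho$ of a rational nilpotent orbit of
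Calabi--Yau type.
\end{prop}

\begin{proof}
Every polymatroid has the form $I\mapsto\operatorname{rank}_M(\bigcup_{i\in I}E_i)$ for a
loopless matroid $M$ on a set $E_1\sqcup\cdots\sqcup E_r$ \cite[\S11.1]{Ox}. The graded
M\"obius algebra of $M$ has a basis $\{\mathsf y_\Phi\}$ indexed by the flats. The product
$\mathsf y_\Phi\mathsf y_\Psi$ is $\mathsf y_{\Phi\vee\Psi}$ if the ranks add, and is zero
otherwise.

Let $V$ be the intersection cohomology module of $M$. It contains the M\"obius algebra
as a submodule, and $V^0=\QQ\cdot1$. It has a Poincar\'e pairing for which every
positive combination of all the $\mathsf y_\Phi$ of rank one satisfies hard Lefschetz and
the Hodge--Riemann relations (\cite[Thm. 1.6]{BHMPW}; see \cite{AHL} for real
coefficients).

Let $N_i$ be the sum of the $\mathsf y_\Phi$ over the rank one flats which meet $E_i$. The
construction above gives a nilpotent orbit. In it, $N_I^k\cdot1$ is a positive
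combination of the $\mathsf y_\Phi$ for the rank $k$ flats spanned by subsets of
$\bigcup_{i\in I}E_i$. This is nonzero exactly when $k$ is at most the rank of that set.
\end{proof}

\section{Examples}

\subsection{Inequalities}

By Theorem \ref{thm poly}, every Calabi--Yau degeneration in four variables satisfies
Ingleton's inequality \cite{In}:
\begin{multline}\label{eq ing}
\rho(1)+\rho(2)+\rho(34)+\rho(123)+\rho(124)\\
\le\rho(12)+\rho(13)+\rho(14)+\rho(23)+\rho(24).
\end{multline}
For four subspaces, every linear inequality follows from the polymatroid axioms and
the permutations of \eqref{eq ing} \cite{HRSV}. So this is the complete list for
Calabi--Yau degenerations with $r=4$. For every larger $r$, Kinser \cite{Ki} gives a
further inequality which does not follow from those for fewer subspaces. Thus new
constraints on Calabi--Yau degenerations appear in every number of variables
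$r\ge4$.

Theorem \ref{thm main} also constrains the sizes of the Yukawa couplings. Write
\[
\kappa_{i_1\cdots i_d}:=\epsilon\,Q(N_{i_1}\cdots N_{i_d}\Omega_\infty,\overline\Omega_\infty).
\]
For $d=3$, the reverse Khovanskii--Teissier inequality \cite{LX,JL}, applied to the nef
classes $h_1,h_2,h_3$ on $Y$, gives
\begin{equation}\label{eq rkt}
\kappa_{111}\,\kappa_{233}\le3\,\kappa_{112}\,\kappa_{133}.
\end{equation}

\subsection{Counterexamples}

Each of the following is a rational nilpotent orbit of Calabi--Yau type. In
particular, each face of its cone determines a rational polarizable boundary
stratum. None of them is the nilpotent orbit of a Calabi--Yau degeneration.

\subsubsection{Hodge numbers $(1,3,3,1)$}

Consider the cubic
\[
P=14x^3+6x^2y+24x^2z+12xyz+6xz^2+3yz^2 ,
\]
which is due to Huh \cite{Hu1}. Its Hessian is $6$ times the matrix
\[
\begin{pmatrix}
14x+2y+8z&2x+2z&8x+2y+2z\\
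2x+2z&0&2x+z\\
8x+2y+2z&2x+z&2x+y
\end{pmatrix}.
\]
The determinant of this matrix is $4x^2y+8x^2z+8xyz+2xz^2+2yz^2$. On the positive
orthant, its leading principal minors have signs $+,-,+$, so its signature is
$(1,2)$.

Let $V$ be the quotient of $\QQ[\partial_x,\partial_y,\partial_z]$ by the annihilator of $P$.
Its graded pieces have dimensions $1,3,3,1$. The positivity of $P$ and the signature
just computed are the hypotheses of \S5.3, so $V$ gives a nilpotent orbit. Up to a
common factor,
\[
\kappa_{111}=14,\qquad\kappa_{233}=1,\qquad\kappa_{112}=\kappa_{133}=2 .
\]
This violates \eqref{eq rkt}.

\subsubsection{Hodge numbers $(1,7,7,1)$}

Apply Proposition \ref{prop all} to the Fano matroid. This matroid is modular, so its
intersection cohomology module is its M\"obius algebra, with graded dimensions
$1,7,7,1$. We obtain a cone with seven rays, indexed by the points of
$\PP^2(\mathbb F_2)$. Each ray has type II, and each pair of rays has type III. A triple
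has type III if it is a line, and type IV otherwise.

The Fano matroid is representable only in characteristic two. By Theorem
\ref{thm poly}(i), no Calabi--Yau degeneration of threefolds has this pattern of types,
whatever its Hodge numbers. Deleting any one point leaves a matroid which is
representable over $\QQ$. So by Theorem \ref{thm poly}(ii), the values of $\rho$ on any
six of the seven rays do occur for abelian threefolds. The obstruction is visible
only on the whole cone.

\subsubsection{Four variables in weight four}

Let $\rho(i)=2$ for $1\le i\le4$. Let $\rho(ij)=3$ for all pairs except $\{3,4\}$, and let
$\rho=4$ on $\{3,4\}$ and on all larger sets. This is the polymatroid underlying the
V\'amos matroid. Proposition \ref{prop all} realizes it by a nilpotent orbit of weight
four. The two sides of \eqref{eq ing} are $16$ and $15$. Hence no positive multiple of
$\rho$ comes from a Calabi--Yau degeneration, in any dimension.

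\end{document}
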